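\documentclass[reqno,11pt]{amsart}

\usepackage{amssymb}
\newtheorem{MainTheorem}{Theorem}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\newcommand{\ed}{\mathrm{d}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}

\title[Monotone valuations and the mixed volume]{Monotone valuations and the characterization of the mixed volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{52A39, 52B45}
\keywords{Mixed volume, monotone valuation, area measure, centroid map}

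\begin{abstract}
We determine the functions of $n$ convex bodies in $\R^n$ which are Minkowski additive and increasing in each variable and vanish whenever two arguments are parallel segments: they are the non-negative linear combinations of the mixed volumes $V(\pm K_1,\ldots,\pm K_n)$. This solves the characterization problem of Milman and Schneider for arbitrary convex bodies in every dimension.

For $k \leq n$ variables, the same conditions single out sums of reflected polarizations of monotone valuations. We classify these valuations in terms of divergence-free tensor measures on the sphere.

As an application, we show that in each degree $2 \leq k \leq n-2$ there is a monotone valuation which is not a limit of non-negative combinations of mixed volumes.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General background}

Let $\K^n$ be the set of non-empty compact convex subsets of $\R^n$, $n \geq 2$. The mixed volume is the symmetric function $V:(\K^n)^n \to \R$ with
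\begin{displaymath}
 \vol(t_1K_1+\cdots+t_mK_m)=\sum_{i_1,\ldots,i_n} t_{i_1} \cdots t_{i_n} V(K_{i_1},\ldots,K_{i_n}), \quad t_i \geq 0.
\end{displaymath}
Milman and Schneider \cite{milman_schneider} asked to what extent $V$ is determined by its most elementary properties. For a function $F:(\K^n)^k \to \R$, consider the following conditions.
\begin{enumerate}
 \item[(A)] $F$ is Minkowski additive in each variable.
 \item[(M)] $F$ is increasing in each variable with respect to inclusion.
 \item[(S)] $F$ vanishes whenever two of its arguments are parallel segments.
\end{enumerate}
We call $F$ {\it admissible} if it satisfies all three. Neither continuity, nor symmetry in the arguments, nor any kind of invariance is required.

\begin{Theorem}[Milman--Schneider \cite{milman_schneider}]
 A function of $n$ centrally symmetric convex bodies in $\R^n$ which satisfies {\rm (A), (M), (S)} is a constant multiple of the mixed volume.
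\end{Theorem}

The analogous characterization of the mixed discriminant is due to Florentin, Milman and Schneider \cite{florentin_milman_schneider}.

Central symmetry enters in an essential way. Differences of support functions of zonotopes are dense among even functions, so that $F$ is determined by its values on segments. These values carry no information on the odd parts of support functions. In fact the statement has to be modified for general bodies, because
\begin{displaymath}
 (K_1,\ldots,K_n) \mapsto V(\epsilon_1K_1,\ldots,\epsilon_nK_n)
\end{displaymath}
is admissible for every choice of signs $\epsilon_i$. Milman and Schneider were able to treat general bodies in the plane. As far as we know, the problem has remained open for all $n \geq 3$.

Admissible functions of fewer than $n$ variables arise from valuations. A map $\mu:\K^n \to \R$ is a {\it valuation} if $\mu(K \cup L)+\mu(K \cap L)=\mu(K)+\mu(L)$ whenever $K \cup L$ is convex. Let $\mathcal M_k=\mathcal M_k(\R^n)$ be the cone of valuations which are translation invariant, homogeneous of degree $k$ and {\it monotone}, i.e. increasing with respect to inclusion. Each $\mu \in \mathcal M_k$ has a polarization $\bar\mu:(\K^n)^k \to \R$, and $\bar \mu$ is admissible, see Proposition \ref{prop_known}. The standard examples are the mixed volumes
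\begin{equation} \label{eq_mixed_volume_valuation}
 K \mapsto V(K[k],C_1,\ldots,C_{n-k}),
\end{equation}
where $K[k]$ stands for $k$ copies of $K$. In three degrees there are no other examples.

\begin{Theorem}[Firey \cite{firey}, McMullen \cite{mcmullen90}, Hadwiger \cite{hadwiger}] \label{thm_extreme_degrees}
 If $k \in \{1,n-1,n\}$, then each element of $\mathcal M_k$ is a non-negative multiple of a valuation of the form \eqref{eq_mixed_volume_valuation}.
\end{Theorem}

Less is known in the other degrees. By Alesker's solution of McMullen's conjecture \cite{alesker01}, {\it linear} combinations of mixed volumes are dense among the continuous translation invariant valuations. The cone obtained from {\it non-negative} combinations was studied by Dang and Xiao \cite{dang_xiao}. Bernig and Fu \cite{bernig_fu} showed that a smooth valuation is monotone precisely when its first variation is non-negative.

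Our approach to these questions starts from a result about area measures. A smooth area measure $\Phi$ assigns to each $K \in \K^n$ a signed measure $\Phi(K)$ on the unit sphere, by integrating a translation invariant differential form over the normal cycle of $K$. It is the {\it first variation} of a valuation $\mu$ if
\begin{displaymath}
 \left.\frac{\ed}{\ed t}\right|_{t=0} \mu(K+tL)=\int_{S^{n-1}} h_L \,\ed\Phi(K) \quad \text{for all } K,L \in \K^n,
\end{displaymath}
where $h_L$ denotes the support function.

\begin{Theorem}[Bernig \cite{bernig_dual}] \label{thm_bernig}
 A smooth area measure $\Phi$ is the first variation of a smooth valuation if and only if its centroid $\int_{S^{n-1}} u \,\ed\Phi(K)(u)$ vanishes for all $K$.
\end{Theorem}

The unitarily invariant case was proved earlier by Wannerer \cite{wannerer}. One may read Theorem \ref{thm_bernig} as saying that translation invariance in $L$ forces the expression $\int h_L \,\ed\Phi(K)$ to come from a {\it symmetric} multilinear form. The mechanism of the proof is relevant for us: the obstruction to being a first variation is recovered from the centroid, by commuting a second order operator with the coordinate functions of the sphere and then contracting.

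\subsection{Results of the present paper}

Put $\Sigma_k:=\{\epsilon \in \{\pm 1\}^k: \epsilon_1=1\}$. Our first main theorem says that reflections account for all admissible functions of $n$ variables.

\begin{MainTheorem} \label{mainthm_mixed_volume}
 Let $n \geq 2$. A function $F:(\K^n)^n \to \R$ is admissible if and only if
 \begin{displaymath}
  F(K_1,\ldots,K_n)=\sum_{\epsilon \in \Sigma_n} c_\epsilon V(\epsilon_1K_1,\ldots,\epsilon_nK_n)
 \end{displaymath}
 with constants $c_\epsilon \geq 0$. These constants are uniquely determined by $F$.
\end{MainTheorem}

Two normalizations suffice to isolate the mixed volume itself.

\begin{Corollary} \label{cor_mixed_volume}
 Let $F:(\K^n)^n \to \R$ be admissible. Suppose that $F(K,\ldots,K)=\vol(K)$ holds for two bodies with interior points, exactly one of which has a center of symmetry. Then $F=V$.
\end{Corollary}

Condition (M) cannot be replaced by continuity and translation invariance. Indeed, if $\lambda(K)$ is the integral of $h_K$ against a spherical harmonic of degree $3$, then $\lambda(K_1) \cdots \lambda(K_n)$ has these properties and satisfies (A) and (S).

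Theorem \ref{mainthm_mixed_volume} is the top degree case of the next statement. It shows that both the valuation property and, up to reflections, the symmetry in the arguments follow from (A), (M) and (S).

\begin{MainTheorem} \label{mainthm_polarization}
 Let $2 \leq k \leq n$. A function $F:(\K^n)^k \to \R$ is admissible if and only if
 \begin{displaymath}
  F(K_1,\ldots,K_k)=\sum_{\epsilon \in \Sigma_k} \bar\mu_\epsilon(\epsilon_1K_1,\ldots,\epsilon_kK_k)
 \end{displaymath}
 with $\mu_\epsilon \in \mathcal M_k$. These valuations are uniquely determined by $F$.
\end{MainTheorem}

Theorem \ref{thm_bernig} cannot be applied directly to prove this, since an admissible function is neither smooth nor local. The main step is to show that it is local up to the antipodal map. For this we use a zonoid which, at a given pair of antipodal directions, is invisible to $F$, but which is positively curved away from them. We can then split $F$ into $2^{k-1}$ local pieces, each of which has vanishing centroid, and carry over the argument of \cite{bernig_dual} to these pieces.

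The same method describes the cone $\mathcal M_k$. Let $E$ be the vector bundle over $S^{n-1}$ with fibers $E_u:=\Sym^2 u^\perp$. For $f \in C^\infty(S^{n-1})$ we have the section $\D^2f:=\nabla^2f+f\,\mathrm{Id}$ of $E$, where $\nabla$ is the Levi-Civita connection of the sphere.

\begin{Definition} \label{def_stress}
 A {\rm tensor measure of order $k-1$} is a product $P=p\,\nu$, where $\nu$ is a finite Borel measure on $S^{n-1}$ and $p$ is a bounded Borel section of $(E^*)^{\otimes (k-1)}$. Two such products are identified if they define the same functional on continuous sections of $E^{\otimes (k-1)}$. We set
 \begin{displaymath}
  G_P(f_1,\ldots,f_k):=\int_{S^{n-1}} f_1\, p(\D^2f_2,\ldots,\D^2f_k) \,\ed\nu, \quad f_i \in C^\infty(S^{n-1}).
 \end{displaymath}
 The tensor measure $P$ is called
 \begin{enumerate}
  \item {\rm positive} if, almost everywhere, $p(A_2,\ldots,A_k) \geq 0$ for all positive semidefinite $A_2,\ldots,A_k$;
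  \item {\rm of determinant type} if, almost everywhere, $p$ is symmetric and vanishes whenever two of its arguments equal the same tensor $\xi \otimes \xi$;
  \item {\rm divergence-free} if, for all smooth sections $Y$ of $TS^{n-1} \otimes E^{\otimes (k-2)}$,
  \begin{displaymath}
   \int_{S^{n-1}} p^{ab\,c_3d_3 \ldots c_kd_k}\, \nabla_a Y_{b\,c_3d_3 \ldots c_kd_k} \,\ed\nu=0.
  \end{displaymath}
 \end{enumerate}
\end{Definition}

\begin{MainTheorem} \label{mainthm_monotone}
 Let $2 \leq k \leq n$. There is a bijection $\mu \leftrightarrow P$ between $\mathcal M_k$ and the set of positive, divergence-free tensor measures of order $k-1$ and of determinant type. It is given by
 \begin{displaymath}
  \bar\mu(K_1,\ldots,K_k)=G_P(h_{K_1},\ldots,h_{K_k})
 \end{displaymath}
 for all bodies with smooth support functions.
\end{MainTheorem}

These tensor measures are spherical counterparts of Lagerberg's positive closed super currents \cite{lagerberg}. The construction of valuations from mixed Monge--Amp\`ere expressions goes back to Alesker, see \cite{alesker19}. Recently, Knoerr \cite{knoerr} characterized smooth area measures within the class of continuous, locally determined ones, and proved that local determination implies the valuation property. In our situation locality is not given and has to be proved.

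For $k=n-1$, Theorems \ref{mainthm_polarization} and \ref{thm_extreme_degrees} show that admissible functions are again sums of mixed volumes. Our last theorem shows that this fails in all the remaining degrees, even after passing to limits.

\begin{MainTheorem} \label{mainthm_not_mixed}
 Let $2 \leq k \leq n-2$. There is some $\mu \in \mathcal M_k$ which does not belong to the closure, with respect to pointwise convergence, of the convex cone generated by the valuations \eqref{eq_mixed_volume_valuation}.
\end{MainTheorem}

The strategy of the proof is taken from the work of Babaee and Huh \cite{babaee_huh} on positive currents: one looks for an extremal element which violates the Hodge index theorem and then applies Milman's converse of the Krein--Milman theorem. Our example is a geodesic Petersen graph in $S^3$, and Theorem \ref{mainthm_monotone} is what allows us to verify that it is extremal among all monotone valuations.

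\subsubsection{Plan of the paper}

Section \ref{sec_additive} contains elementary consequences of (A) and (M) and the facts on valuations which we use.

In Section \ref{sec_localization} we prove that admissible functions are local up to the antipodal map and represent them by tensor measures. Tensor measures with vanishing centroid are studied in Section \ref{sec_centroid}.

Theorems \ref{mainthm_mixed_volume}, \ref{mainthm_polarization} and \ref{mainthm_monotone} are proved in Section \ref{sec_classification}, and the example for Theorem \ref{mainthm_not_mixed} is constructed in Section \ref{sec_example}.

\section{Additive functions and monotone valuations}
\label{sec_additive}

Our reference for convex geometry is \cite{schneider}. Throughout, $k \geq 2$, $B$ is the unit ball, and $C^\infty:=C^\infty(S^{n-1})$. Support functions are restricted to the sphere, so that $h_B=1$.

A function $f \in C^\infty$ is a support function if and only if $\D^2f \geq 0$. In particular, $f+t$ is a support function for large $t$. We have $\D^2\ell=0$ for linear $\ell$, and the tensor $\nabla \D^2f$ is totally symmetric for each $f$. We write $\xi \odot \eta:=\frac12(\xi \otimes \eta+\eta \otimes \xi)$.

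If $\rho$ is a smooth probability density on $\SO(n)$, then
\begin{displaymath}
 (h*\rho)(u):=\int_{\SO(n)} h(\theta u)\rho(\theta) \,\ed\theta
\end{displaymath}
is a smooth support function for each support function $h$. This smoothing is additive and preserves inclusions, and $h*\rho \to h$ uniformly when the support of $\rho$ shrinks to the identity.

\begin{Lemma} \label{lemma_elementary}
 Let $F:(\K^n)^k \to \R$ satisfy {\rm (A)} and {\rm (M)}. Then $F \geq 0$, and $F$ is translation invariant and positively homogeneous in each variable. For bodies contained in $RB$ we have
 \begin{equation} \label{eq_lipschitz}
  |F(K_1,\ldots,K_k)-F(L_1,\ldots,L_k)| \leq R^{k-1}F(B,\ldots,B) \sum_i \|h_{K_i}-h_{L_i}\|_\infty.
 \end{equation}
\end{Lemma}

\proof
By (A) we have $F(\{-x\},K_2,\ldots)=-F(\{x\},K_2,\ldots)$. Both $F(\{x\},K_2,\ldots)$ and $F(\{-x\},K_2,\ldots)$ are increasing in $K_2$, hence independent of $K_2$. Being additive in $K_2$, they vanish. This proves translation invariance, and $F \geq 0$ follows since each body contains a point. The function $t \mapsto F(tK_1,K_2,\ldots)$ on $[0,\infty)$ is additive and non-negative, hence linear. Finally, \eqref{eq_lipschitz} follows from $K_i \subset L_i+\|h_{K_i}-h_{L_i}\|_\infty B$.
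\endproof

Such an $F$ therefore extends to a multilinear form, again denoted by $F$, on the space of differences of support functions. This space contains $C^\infty$. Condition (M) takes the following form.
\begin{enumerate}
 \item[(P)] $F(f_1,\ldots,f_k) \geq 0$ if one of the $f_i$ is non-negative and all the others are support functions.
\end{enumerate}
By the Riesz representation theorem, $F(\cdot,h_{K_2},\ldots,h_{K_k})$ is given by a non-negative measure on the sphere. By linearity, $F(\cdot,f_2,\ldots,f_k)$ is given by a signed measure, which we denote by $\Phi_F(f_2,\ldots,f_k)$.

\begin{Lemma} \label{lemma_extension}
 A multilinear form on $(C^\infty)^k$ which satisfies {\rm (P)} comes from a unique function on $(\K^n)^k$ satisfying {\rm (A)} and {\rm (M)}.
\end{Lemma}

\proof
On bodies with smooth support functions the form is additive, homogeneous and increasing, so it satisfies \eqref{eq_lipschitz} there. It thus has a unique continuous extension, which inherits (A) and (M) by smoothing. Any extension satisfying (A) and (M) is continuous by Lemma \ref{lemma_elementary}.
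\endproof

McMullen \cite{mcmullen77} proved that each $\mu \in \mathcal M_k$ is continuous, and that there is a unique symmetric function $\bar\mu:(\K^n)^k \to \R$, Minkowski additive and positively homogeneous in each variable, with $\bar\mu(K,\ldots,K)=\mu(K)$. On $C^\infty$ it defines the distribution of Goodey and Weil \cite{goodey_weil}. We need two more results.

\begin{Theorem} \label{thm_quoted}
 \begin{enumerate}
  \item {\rm (Bernig--Fu \cite{bernig_fu})} The homogeneous components of a monotone, continuous, translation invariant valuation are monotone.
  \item {\rm (Alesker \cite{alesker00})} If $\mu$ is a continuous, translation invariant valuation of degree $k$ and $f_1,\ldots,f_k \in C^\infty$ satisfy $\bigcap_i \supp f_i=\emptyset$, then $\bar\mu(f_1,\ldots,f_k)=0$.
 \end{enumerate}
\end{Theorem}

\begin{Proposition} \label{prop_known}
 If $\mu \in \mathcal M_k$, then $\bar\mu$ is admissible.
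\end{Proposition}

\proof
For fixed $L$, the valuation $K \mapsto \mu(K+L)$ is monotone. Its component of degree $k-1$ is $K \mapsto k\bar\mu(K[k-1],L)$, which is monotone by Theorem \ref{thm_quoted}(1). Iterating this, we obtain (M).

Let $I=[0,v]$ be a segment. The bodies $L+sI$ and $L+sv+tI$ have union $L+(s+t)I$ and intersection $L+sv$. Hence the polynomial $t \mapsto \mu(L+tI)$ is affine, which means that $\bar\mu(I,I,L,\ldots,L)=0$ for all $L$. Polarization in $L$ gives (S).
\endproof

\section{Localization}
\label{sec_localization}

In this section, $F:(\K^n)^k \to \R$ is admissible. For $U \subset S^{n-1}$ we write $\pm U:=U \cup (-U)$.

\begin{Lemma} \label{lemma_zonoid}
 Let $U$ be an open neighborhood of $u \in S^{n-1}$. There exist a neighborhood $W$ of $u$ and a smooth support function $z$ such that
 \begin{enumerate}
  \item $\D^2z$ is positive definite at each point outside $\pm U$;
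  \item $F(f_1,\ldots,f_k)=0$ whenever $f_1,\ldots,f_k \in C^\infty$, $\supp f_1 \subset W$ and $f_j=z$ for some $j \geq 2$.
 \end{enumerate}
\end{Lemma}

\proof
Choose $0<\delta<1$ so small that $1-\langle x,u\rangle^2>\delta^2$ for all unit vectors $x \notin \pm U$. Let $\rho \geq 0$ be a smooth even function on the sphere which is positive exactly on $\{v:|\langle v,u\rangle|>\delta\}$, and set
\begin{displaymath}
 z(x):=\int_{S^{n-1}} |\langle v,x\rangle| \rho(v) \,\ed v, \qquad W:=\{x \in S^{n-1}:|x-u|<\delta\}.
\end{displaymath}
Then $z$ is the support function of a zonoid. It is smooth, and
\begin{displaymath}
 \D^2z(x)=2\int_{S^{n-1} \cap x^\perp} v \otimes v \,\rho(v) \,\ed v.
\end{displaymath}
The maximum of $\langle v,u\rangle$ over $S^{n-1} \cap x^\perp$ equals $\sqrt{1-\langle x,u\rangle^2}$. For $x \notin \pm U$, the function $\rho$ is therefore positive on a non-empty open subset of $S^{n-1} \cap x^\perp$. Such a set spans $x^\perp$, which proves (1).

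For (2) we may assume that $j=2$ and, by linearity, that $f_3,\ldots,f_k$ are support functions. Let $h_v:=|\langle v,\cdot\rangle|$ be the support function of $[-v,v]$. The measure $\Phi_F(h_v,f_3,\ldots,f_k)$ is non-negative, and by (S) the integral of $h_v$ with respect to it vanishes. So this measure is concentrated on $v^\perp$. If $\rho(v)>0$, then $v^\perp$ does not meet $W$, and hence
\begin{displaymath}
 F(f_1,h_v,f_3,\ldots,f_k)=0.
\end{displaymath}
Since $z$ is a uniform limit of non-negative combinations of such $h_v$, the claim follows from \eqref{eq_lipschitz}.
\endproof

The lemma allows us to weaken the hypothesis in (P) from a global to a local one.

\begin{Proposition} \label{prop_local_positivity}
 Let $f_1,\ldots,f_k \in C^\infty$. If $f_1 \geq 0$ and $\D^2f_j \geq 0$ on $\pm\supp f_1$ for all $j \geq 2$, then $F(f_1,\ldots,f_k) \geq 0$.
\end{Proposition}

\proof
Replacing $f_j$ by $f_j+\eta$ for $j \geq 2$ and letting $\eta \downarrow 0$, we may assume that $\D^2f_j>0$ on $\pm\supp f_1$. Each $u \in \supp f_1$ then has an open neighborhood $U$ with $\D^2f_j \geq 0$ on $\pm U$ for all $j \geq 2$. Take $W$ and $z$ as in Lemma \ref{lemma_zonoid}. Using a partition of unity, we may assume that $\supp f_1$ is contained in one of these sets $W$.

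For large $t$ we have $\D^2(f_j+tz) \geq 0$ everywhere: on $\pm U$ both summands are positive semidefinite, and on the compact complement $\D^2z$ is positive definite. Lemma \ref{lemma_zonoid}(2) and (P) now give
\begin{displaymath}
 F(f_1,f_2,\ldots,f_k)=F(f_1,f_2+tz,\ldots,f_k+tz) \geq 0.
\end{displaymath}
\endproof

For a sign $\epsilon$, put $(\epsilon^*f)(u):=f(\epsilon u)$. Then $\epsilon^*h_K=h_{\epsilon K}$ and $\D^2(\epsilon^*f)(u)=\D^2f(\epsilon u)$, where we use that $E_{-u}=E_u$.

\begin{Proposition} \label{prop_representation}
 There are unique tensor measures $P_\epsilon$, $\epsilon \in \Sigma_k$, of order $k-1$ such that
 \begin{equation} \label{eq_representation}
  F(f_1,\ldots,f_k)=\sum_{\epsilon \in \Sigma_k} G_{P_\epsilon}(\epsilon_1^*f_1,\ldots,\epsilon_k^*f_k), \quad f_i \in C^\infty.
 \end{equation}
 Each $P_\epsilon$ is positive.
\end{Proposition}

\proof
Consider the section
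\begin{displaymath}
 Jf(u):=\left(\D^2f(u),\D^2f(-u)\right)
\end{displaymath}
of $E \oplus E$. We let $|Jf|$ be the larger of the two operator norms, and write $Jf \geq 0$ if both components are positive semidefinite. The value of $Jf$ at a given point can be prescribed arbitrarily. Hence the sections $f_1 \cdot Jf_2 \otimes \cdots \otimes Jf_k$ span the space of smooth sections of $(E \oplus E)^{\otimes(k-1)}$, which shows uniqueness.

Write $\Phi:=\Phi_F$ and $\nu:=\Phi(1,\ldots,1) \geq 0$. By Proposition \ref{prop_local_positivity}, the measure $\Phi(f_2,\ldots,f_k)$ is non-negative on each open set on which $Jf_j \geq 0$ for all $j$. Suppose now that $|Jf_j| \leq c_j$ on an open set $O$, with constants $c_j$. Then
\begin{displaymath}
 \Phi(c_2+s_2f_2,\ldots,c_k+s_kf_k) \geq 0 \quad \text{on } O
\end{displaymath}
for all signs $s_j$. We sum over those signs whose product is $1$, and over those whose product is $-1$. This gives $c_2 \cdots c_k\,\nu \pm \Phi(f_2,\ldots,f_k) \geq 0$, i.e.
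\begin{equation} \label{eq_domination}
 |\Phi(f_2,\ldots,f_k)| \leq c_2 \cdots c_k\, \nu \quad \text{on } O.
\end{equation}

Choose $e_1,\ldots,e_N \in C^\infty$ such that $Je_1,\ldots,Je_N$ is a frame of $E \oplus E$ near the closure of some open set $O$, and let $\mathcal E$ be their real span. By \eqref{eq_domination} and the Radon--Nikodym theorem there is a bounded Borel field $p$ of $(k-1)$-linear forms on $E \oplus E$ over $O$ such that
\begin{equation} \label{eq_density}
 \Phi(f_2,\ldots,f_k)=p(Jf_2,\ldots,Jf_k)\,\nu \quad \text{on } O
\end{equation}
for all $f_j \in \mathcal E$.

We claim that \eqref{eq_density} holds for arbitrary $f_j \in C^\infty$. Let $\sigma$ be the difference of the two sides. Given $x \in O$, choose $f_j' \in \mathcal E$ with $Jf_j'(x)=Jf_j(x)$. Replace the $f_j$ by the $f_j'$ one at a time and apply \eqref{eq_domination} to the differences. We find that for each $\eta>0$ the estimate $|\sigma| \leq \eta \nu$ holds in a neighborhood of $x$. As $x$ is arbitrary, it holds on all of $O$, and thus $\sigma=0$.

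Next, let $f_2,\ldots,f_k$ be rational combinations of the $e_i$. Then $p(Jf_2,\ldots,Jf_k) \geq 0$ almost everywhere on the open set where all components of the $Jf_j$ are positive definite. There are countably many such tuples. By density, almost everywhere $p$ is non-negative on all positive semidefinite arguments.

The fields $p$ obtained on different sets $O$ agree almost everywhere on overlaps, by \eqref{eq_density}. We thus get a bounded field $p$ on the sphere. Let $p_\epsilon$ be its restriction to the first copy of $E$ in the slots $j$ with $\epsilon_j=1$ and to the second copy in the other slots. Then $P_\epsilon:=p_\epsilon \nu$ is positive and \eqref{eq_representation} holds.
\endproof

We record two consequences. If $f_1,\ldots,f_k \in C^\infty$ are supported in a common open hemisphere, then
\begin{equation} \label{eq_separation}
 G_{P_\epsilon}(f_1,\ldots,f_k)=F(\epsilon_1^*f_1,\ldots,\epsilon_k^*f_k).
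\end{equation}
Indeed, on expanding the right hand side by \eqref{eq_representation}, each of the other terms has an argument supported in the opposite hemisphere.

Admissibility is preserved under permutations of the arguments, so \eqref{eq_representation} has an analogue in which any given argument is the undifferentiated one. It follows that for $i \neq j$
\begin{equation} \label{eq_vanishing}
 F(f_1,\ldots,f_k)=0 \quad \text{if } \D^2f_j=0 \text{ on } \pm\supp f_i.
\end{equation}

\section{Tensor measures with vanishing centroid}
\label{sec_centroid}

We say that a tensor measure $P$ of order $k-1$ has {\it vanishing centroid} if $G_P(\ell,f_2,\ldots,f_k)=0$ for all linear $\ell$ and all $f_j \in C^\infty$. The next two propositions are a version of Theorem \ref{thm_bernig} in which no smoothness, no symmetry and no valuation property is assumed. Note that $P$ is determined by $G_P$, as in the proof of Proposition \ref{prop_representation}.

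\begin{Proposition} \label{prop_order_one}
 For a tensor measure $Q=q\,\nu$ of order $1$, the following are equivalent:
 \begin{enumerate}
  \item $Q$ has vanishing centroid;
  \item $Q$ is divergence-free;
  \item $G_Q$ is symmetric.
 \end{enumerate}
 In this case
 \begin{equation} \label{eq_dirichlet}
  G_Q(f,g)=\int_{S^{n-1}} \left(fg \tr q-q(\nabla f \odot \nabla g)\right) \ed\nu.
 \end{equation}
\end{Proposition}

\proof
We extend $q$ by zero to skew-symmetric tensors. Then (2) means that $\int q(\nabla X)\,\ed\nu=0$ for each vector field $X$.

Assume (1). For the coordinate functions $u_a$ on the sphere we have $\nabla^2u_a=-u_a \mathrm{Id}$, and therefore $\D^2(u_ag)=u_a\nabla^2g+2\nabla u_a \odot \nabla g$ for all $g \in C^\infty$. Hence
\begin{displaymath}
 u_a\D^2(u_bg)-u_b\D^2(u_ag)=2\,\xi_{ab} \odot \nabla g, \qquad \xi_{ab}:=u_a\nabla u_b-u_b\nabla u_a.
\end{displaymath}
Since $\nabla \xi_{ab}$ is skew-symmetric, $\xi_{ab} \odot \nabla g$ is the symmetric part of $\nabla(g\xi_{ab})$. Consequently
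\begin{displaymath}
 2\int_{S^{n-1}} q(\nabla(g\xi_{ab})) \,\ed\nu=G_Q(u_a,u_bg)-G_Q(u_b,u_ag)=0.
\end{displaymath}
Every vector field can be written as $X=\sum_{a<b} \langle X,\xi_{ab}\rangle \xi_{ab}$. Inserting $g=\langle X,\xi_{ab}\rangle$ and summing over $a<b$ yields (2).

If (2) holds, then the choice $X=f\nabla g$ gives \eqref{eq_dirichlet} and hence (3). Finally, (3) implies (1) because $\D^2\ell=0$ for linear $\ell$.
\endproof

\begin{Proposition} \label{prop_centroid}
 For a tensor measure $P=p\,\nu$ of order $k-1$, the following are equivalent:
 \begin{enumerate}
  \item $P$ has vanishing centroid;
  \item $P$ is of determinant type and divergence-free;
  \item $G_P$ is symmetric.
 \end{enumerate}
\end{Proposition}

\proof
By Proposition \ref{prop_order_one} we may suppose that $k \geq 3$. Assume (1). Fixing all arguments of $G_P$ except the first and the $j$-th, we obtain a tensor measure of order $1$ with vanishing centroid. By Proposition \ref{prop_order_one}, $G_P$ is invariant under the transposition $(1\,j)$. This proves (3), and the converse is again clear.

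To compare with (2), consider the condition
\begin{equation} \label{eq_partial_divergence}
 \int_{S^{n-1}} p(\nabla X,\D^2f_3,\ldots,\D^2f_k) \,\ed\nu=0 \quad \text{for all } X,f_3,\ldots,f_k,
\end{equation}
where $\nabla X$ is understood to be symmetrized. By Proposition \ref{prop_order_one}, (3) holds if and only if $p$ is symmetric almost everywhere and \eqref{eq_partial_divergence} holds.

Suppose that this is the case. Let $\phi \in C^\infty$, let $Y$ be a vector field, and take the complex valued arguments $f_3=t^{-2}e^{it\phi}$ and $X=t^{-1}e^{-it\phi}Y$ in \eqref{eq_partial_divergence}. In the limit $t \to \infty$ we obtain
\begin{displaymath}
 \int_{S^{n-1}} p(\nabla\phi \odot Y,\nabla\phi \otimes \nabla\phi,\D^2f_4,\ldots,\D^2f_k) \,\ed\nu=0.
\end{displaymath}
Since $Y$ is arbitrary, it follows, by letting the functions run through a countable dense set, that almost everywhere
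\begin{equation} \label{eq_bianchi}
 p(\xi \odot \eta,\xi \otimes \xi,\cdot,\ldots,\cdot)=0 \quad \text{for all } \xi,\eta.
\end{equation}
In particular, $P$ is of determinant type.

It remains to show that, for $P$ of determinant type, \eqref{eq_partial_divergence} is equivalent to $P$ being divergence-free. For such $P$ we get \eqref{eq_bianchi} by differentiating $p(\xi \otimes \xi,\xi \otimes \xi,\ldots)=0$. This means that the symmetrization of $p^{ab\,c_3d_3\ldots}$ over $a,c_j,d_j$ vanishes for each $j \geq 3$. The sections
\begin{displaymath}
 Y=X \otimes \D^2f_3 \otimes \cdots \otimes \D^2f_k
\end{displaymath}
span all smooth sections of $TS^{n-1} \otimes E^{\otimes(k-2)}$. When we insert such a section in Definition \ref{def_stress}(3), the terms in which $\nabla$ falls on some $\D^2f_j$ drop out, since $\nabla\D^2f_j$ is totally symmetric. The remaining term is the left hand side of \eqref{eq_partial_divergence}.
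\endproof

\begin{Proposition} \label{prop_valuation}
 If $P$ is a positive tensor measure of order $k-1$ with vanishing centroid, then there is a unique $\mu \in \mathcal M_k$ with $\bar\mu=G_P$ on $C^\infty$.
\end{Proposition}

\proof
Positivity of $P$ gives (P) for the first argument of $G_P$, and by Proposition \ref{prop_centroid} for all arguments. Let $G:(\K^n)^k \to \R$ be the extension provided by Lemma \ref{lemma_extension}. It is symmetric, and $\mu(K):=G(K,\ldots,K)$ is monotone, translation invariant and homogeneous of degree $k$. We have to show that $\mu$ is a valuation.

Let $h,h',h_3,\ldots,h_k$ be support functions with $h=h'$ on an open set $O$. If $f \in C^\infty$ has compact support in $O$, then
\begin{displaymath}
 G_P(f,h*\rho-h'*\rho,h_3*\rho,\ldots,h_k*\rho)=0
\end{displaymath}
as soon as the support of $\rho$ is close to the identity. Passing to the limit by \eqref{eq_lipschitz}, we see that
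\begin{equation} \label{eq_locally_determined}
 \Phi_G(h,h_3,\ldots,h_k)=\Phi_G(h',h_3,\ldots,h_k) \quad \text{on } O.
\end{equation}

Now let $K \cup L$ be convex. Put $h:=h_{K \cup L}=\max(h_K,h_L)$, $a:=h-h_K$ and $b:=h-h_L$. Then $h_{K \cap L}=\min(h_K,h_L)=h-a-b$. On the open set $\{a \neq 0\}$ we have $h=h_L$. By \eqref{eq_locally_determined},
\begin{displaymath}
 G(a,b,h_3,\ldots,h_k)=\int_{S^{n-1}} a \,\ed\Phi_G(h-h_L,h_3,\ldots,h_k)=0,
\end{displaymath}
and by linearity the same is true if the $h_j$ are differences of support functions. The quantity $\mu(K \cup L)+\mu(K \cap L)-\mu(K)-\mu(L)$ equals
\begin{displaymath}
 G(h[k])+G((h-a-b)[k])-G((h-a)[k])-G((h-b)[k]).
\end{displaymath}
After expanding, only terms remain in which both $a$ and $b$ occur, and all of these vanish.
\endproof

\section{The classification}
\label{sec_classification}

The last ingredient is that translation invariance, which is known for $F$, is inherited by each of its local pieces.

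\begin{Lemma} \label{lemma_pieces}
 Let $F$ be admissible. Then each of the tensor measures $P_\epsilon$ from Proposition \ref{prop_representation} has vanishing centroid.
\end{Lemma}

\proof
Let $\ell$ be linear and $f_2,\ldots,f_k \in C^\infty$. Using a partition of unity, we may assume that $f_2$ is supported in an open hemisphere. Let $\chi \in C^\infty$ be supported in the same hemisphere and equal to $1$ near $\supp f_2$. The integrand defining $G_{P_\epsilon}$ vanishes outside $\supp f_2$. Together with \eqref{eq_separation} this gives
\begin{align*}
 G_{P_\epsilon}(\ell,f_2,\ldots,f_k) & =G_{P_\epsilon}(\chi\ell,f_2,\chi f_3,\ldots,\chi f_k)\\
 & =F\left(\chi\ell,\epsilon_2^*f_2,\epsilon_3^*(\chi f_3),\ldots,\epsilon_k^*(\chi f_k)\right).
\end{align*}
The function $\chi\ell$ is linear near $\supp f_2$ and zero near $-\supp f_2$. Hence $\D^2(\chi\ell)=0$ on $\pm\supp(\epsilon_2^*f_2)$, and the last expression vanishes by \eqref{eq_vanishing}.
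\endproof

\proof[Proof of Theorem \ref{mainthm_monotone}]
Let $\mu \in \mathcal M_k$. By Proposition \ref{prop_known}, $F:=\bar\mu$ is admissible, so Proposition \ref{prop_representation} provides positive tensor measures $P_\epsilon$. If $\epsilon \neq (1,\ldots,1)$, then \eqref{eq_separation} and Theorem \ref{thm_quoted}(2) show that $G_{P_\epsilon}$ vanishes on functions supported in a common open hemisphere. Hence $P_\epsilon=0$, and $\bar\mu=G_P$ with $P:=P_{(1,\ldots,1)}$. Since $\bar\mu$ is symmetric, $P$ is of determinant type and divergence-free by Proposition \ref{prop_centroid}. It is determined by $\mu$.

Conversely, a tensor measure as in the theorem has vanishing centroid by Proposition \ref{prop_centroid}, and it comes from a unique $\mu \in \mathcal M_k$ by Proposition \ref{prop_valuation}.
\endproof

\proof[Proof of Theorem \ref{mainthm_polarization}]
A function of the stated form is admissible by Proposition \ref{prop_known}. Conversely, let $F$ be admissible. By Proposition \ref{prop_representation}, Lemma \ref{lemma_pieces} and Proposition \ref{prop_valuation}, there are $\mu_\epsilon \in \mathcal M_k$ with $\bar\mu_\epsilon=G_{P_\epsilon}$. Equation \eqref{eq_representation} is the asserted formula for bodies with smooth support functions. Both sides are continuous, so it holds for all bodies.

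In any decomposition of this kind, the tensor measures which correspond to the $\mu_\epsilon$ by Theorem \ref{mainthm_monotone} satisfy \eqref{eq_representation}. They are therefore determined by $F$, and so are the $\mu_\epsilon$.
\endproof

\proof[Proof of Theorem \ref{mainthm_mixed_volume}]
By the case $k=n$ of Theorem \ref{thm_extreme_degrees}, the cone $\mathcal M_n$ consists of the non-negative multiples of the volume. Apply Theorem \ref{mainthm_polarization}.
\endproof

\proof[Proof of Corollary \ref{cor_mixed_volume}]
Write $F$ as in Theorem \ref{mainthm_mixed_volume}. The centrally symmetric body gives $\sum_\epsilon c_\epsilon=1$. Let $K$ be the other body and $v_j:=V(K[n-j],-K[j])$. By the Alexandrov--Fenchel inequality this positive sequence is log-concave, and $v_0=v_n=\vol(K)$. If $v_j=v_0$ for some $0<j<n$, then the sequence is constant. The equality case of Minkowski's first inequality then makes $K$ and $-K$ homothetic, which is excluded. Hence $v_j>\vol(K)$ for $0<j<n$, and $F(K,\ldots,K)=\vol(K)$ forces $c_\epsilon=0$ for $\epsilon \neq (1,\ldots,1)$.
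\endproof

\section{Monotone valuations which do not come from mixed volumes}
\label{sec_example}

We first work in $\R^4=\C^2$ and in degree $2$. Here Theorem \ref{mainthm_monotone} identifies $\mathcal M_2$ with the cone of positive semidefinite, divergence-free tensor measures of order $1$ on $S^3$.

Let $\Gamma \subset S^3$ be a finite embedded graph whose edges $e$ are geodesic arcs, and let real numbers $t_e$ be given. With $\tau$ denoting a unit tangent vector, set
\begin{displaymath}
 Q:=\sum_e t_e\, \tau \otimes \tau\; \mathcal H^1|_e.
\end{displaymath}
Along a geodesic we have $\langle \nabla_\tau X,\tau\rangle=\frac{\ed}{\ed s}\langle X,\tau\rangle$. Hence $Q$ is divergence-free if and only if
\begin{equation} \label{eq_balancing}
 \sum_{e \ni x} t_e \tau_e(x)=0 \quad \text{for each vertex } x,
\end{equation}
where $\tau_e(x)$ is the unit vector at $x$ which points into $e$. If in addition $t_e \geq 0$, then $Q$ corresponds to some $\mu \in \mathcal M_2$, and \eqref{eq_dirichlet} reads
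\begin{equation} \label{eq_graph_form}
 \bar\mu(f,g)=\sum_e t_e \int_e (fg-f'g') \,\ed s.
\end{equation}

\begin{Proposition} \label{prop_petersen}
 There is a non-zero $\mu \in \mathcal M_2(\R^4)$ which spans an extreme ray of $\mathcal M_2(\R^4)$ and violates the inequality
 \begin{equation} \label{eq_af}
  \bar\mu(K,B)^2 \geq \mu(K)\mu(B)
 \end{equation}
 for some $K \in \K^4$.
\end{Proposition}

\proof
Let $\zeta:=e^{2\pi i/5}$ and let $r>0$ be small. For $j \in \mathbb Z/5$ put
\begin{displaymath}
 a_j:=(\zeta^j,r\zeta^{2j}), \qquad b_j:=(r\zeta^j,\zeta^{2j}).
\end{displaymath}
The vertices of $\Gamma$ are the radial projections of these ten vectors to $S^3$. The edges are the shortest arcs $a_ja_{j+1}$, $b_jb_{j+2}$ and $a_jb_j$. For $r=0$, the edges of the first two kinds form the great circles in $\C \times 0$ and $0 \times \C$, and the remaining ones are five disjoint arcs which meet these circles orthogonally. For small $r$, the graph $\Gamma$ is thus embedded, connected and trivalent.

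Let $c:=\zeta+\zeta^{-1}$, so that $\zeta^2+\zeta^{-2}=c-\sqrt5$. Then
\begin{align*}
 a_{j+1}+a_{j-1} & =ca_j-\sqrt5\, r\,(0,\zeta^{2j})=ca_j-w(b_j-ra_j),\\
 b_{j+2}+b_{j-2} & =cb_j-\sqrt5\, r\,(\zeta^{j},0)=cb_j-w(a_j-rb_j),
\end{align*}
where $w:=\sqrt5\,r/(1-r^2)>0$. For an edge $e=xy$ set $t_e:=w|x \wedge y|$ if $e$ is of the form $a_jb_j$, and $t_e:=|x \wedge y|$ otherwise. The vector $|x \wedge y|\,\tau_e(x)$ is $|x|$ times the component of $y$ orthogonal to $x$. So the two identities above give \eqref{eq_balancing}. Let $Q$ and $\mu$ be the resulting tensor measure and valuation.

Suppose that $\mu=\mu'+\mu''$ with $\mu',\mu'' \in \mathcal M_2$. By Theorem \ref{mainthm_monotone}, $Q=Q'+Q''$ with $Q',Q''$ positive semidefinite and divergence-free. Since $Q$ has rank one, $Q'=\theta Q$ for a Borel function $0 \leq \theta \leq 1$ on $\Gamma$. Testing with vector fields supported near an interior point of an edge shows that $\theta$ is almost everywhere equal to a constant $\theta_e$ on each edge $e$. The weights $\theta_et_e$ then satisfy \eqref{eq_balancing}. At each vertex, two of the three vectors $\tau_e(x)$ are linearly independent, so the relation \eqref{eq_balancing} is unique up to a factor. As all $t_e$ are non-zero, the numbers $\theta_e$ of adjacent edges agree. Since $\Gamma$ is connected, $\mu'$ is a multiple of $\mu$.

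Finally, let $f(z_1,z_2):=|z_1|^2-|z_2|^2$. As $r \to 0$, the weights of the edges $a_jb_j$ tend to $0$ and all other weights tend to $\sin(2\pi/5)$. On the two limiting circles $f$ equals $1$ and $-1$, respectively. By \eqref{eq_graph_form},
\begin{displaymath}
 \bar\mu(f,1) \to 0, \qquad \bar\mu(f,f) \to 4\pi\sin\frac{2\pi}{5}, \qquad \bar\mu(1,1) \to 4\pi\sin\frac{2\pi}{5}.
\end{displaymath}
Thus $\bar\mu(f,1)^2-\bar\mu(f,f)\bar\mu(1,1)<0$ for small $r$. This expression does not change if a constant is added to $f$. So \eqref{eq_af} fails for the body with $h_K=f+t$, $t$ large.
\endproof

\proof[Proof of Theorem \ref{mainthm_not_mixed}]
Let $\mu$ be as in Proposition \ref{prop_petersen}, normalized by $\mu(B)=1$, where $B$ is the unit ball of $\R^4$. The set
\begin{displaymath}
 \mathcal C:=\{\psi \in \mathcal M_2(\R^4):\psi(B)=1\}
\end{displaymath}
is convex. It is closed in the topology of pointwise convergence, and it is compact since $0 \leq \psi(K) \leq R^2$ for $K \subset RB$. Let $\mathcal A \subset \mathcal C$ be the closed subset of valuations which satisfy \eqref{eq_af} for all $K$. By Milman's theorem \cite[Theorem 3.25]{rudin}, each extreme point of the closed convex hull of $\mathcal A$ belongs to $\mathcal A$. Since $\mu$ is an extreme point of $\mathcal C$ and $\mu \notin \mathcal A$, we conclude that $\mu$ is not in the closed convex cone generated by $\mathcal A$.

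Now write $\R^n=\R^4 \times \R^{k-2} \times \R^{n-k-2}$ and let $\pi$ be the projection onto the product of the first two factors. With $\mu(\emptyset):=0$, define
\begin{displaymath}
 \tilde\mu(K):=\int_{\R^{k-2}} \mu\left(\{x \in \R^4:(x,y) \in \pi K\}\right) \ed y, \quad K \in \K^n.
\end{displaymath}
The integrand is bounded, upper semicontinuous and compactly supported. If $K \cup L$ is convex, then $\pi(K \cap L)=\pi K \cap \pi L$. It follows that $\tilde\mu \in \mathcal M_k(\R^n)$.

Let $I_1,\ldots,I_{k-2}$ be the unit coordinate segments of $\R^{k-2}$. For $K \subset \R^4$ we have $\tilde\mu(sK+\sum_i t_iI_i)=s^2t_1 \cdots t_{k-2}\,\mu(K)$. Hence the linear map
\begin{displaymath}
 \mathcal M_k(\R^n) \to \mathcal M_2(\R^4), \qquad \psi \mapsto \left[K \mapsto \bar\psi(K,K,I_1,\ldots,I_{k-2})\right]
\end{displaymath}
sends $\tilde\mu$ to $\frac{2}{k!}\mu$. By the polarization formula, this map is continuous for pointwise convergence. It sends the valuation \eqref{eq_mixed_volume_valuation} to
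\begin{displaymath}
 K \mapsto V(K,K,I_1,\ldots,I_{k-2},C_1,\ldots,C_{n-k}),
\end{displaymath}
which by the Alexandrov--Fenchel inequality is zero or a positive multiple of an element of $\mathcal A$. Therefore $\tilde\mu$ is not in the closed convex cone generated by the valuations \eqref{eq_mixed_volume_valuation}.
\endproof

\end{document}
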